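\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hscale=0.72,vscale=0.78,centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{Exa}[theorem]{Example}
\newtheorem{Question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\newcommand{\flag}{\mathcal{B}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\seed}{\mathfrak{s}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

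\title{Haiman's positivity conjecture for covexillary permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haiman conjectured that every Kazhdan--Lusztig basis element of the Hecke algebra of $S_n$ has an $h$-positive Frobenius character. For smooth permutations this is equivalent to the positivity part of the Shareshian--Wachs conjecture, which was recently proved. We prove Haiman's conjecture for all permutations that avoid the pattern $3412$, and for arbitrary products of the corresponding basis elements. The proof realizes Zelevinsky's small resolutions as coefficients in charts of a quantum cluster variety, on which the monomial characters are theta functions. The conjecture remains open for general permutations.
\end{abstract}

\maketitle

\section{Introduction}

Put $v=q^{\frac12}$. The \emph{Hecke algebra} $H_n$ is the $\mathbb{Q}(v)$-algebra with basis $\{T_w\}_{w\in S_n}$ and multiplication determined by
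\begin{align*}
T_wT_{w'}&=T_{ww'}&&\text{if }\ell(ww')=\ell(w)+\ell(w'),\\
(T_s-q)(T_s+1)&=0&&\text{if $s$ is a simple transposition.}
\end{align*}
Kazhdan and Lusztig \cite{KL79} constructed a second basis $\{C'_w\}_{w\in S_n}$. Its elements are fixed by the ring involution $v\mapsto v^{-1}$, $T_w\mapsto T_{w^{-1}}^{-1}$, and satisfy
\[
q^{\frac{\ell(w)}{2}}C'_w=\sum_{y\leq w}P_{y,w}(q)T_y,
\]
with $P_{w,w}=1$ and $2\deg P_{y,w}<\ell(w)-\ell(y)$ for $y<w$.

Both bases come from the variety $\flag$ of complete flags in an $n$-dimensional vector space. For $w\in S_n$ set $r_{i,j}(w)=|\{k\leq i;\,w(k)\leq j\}|$ and
\[
\Omega_w=\{(V_\bullet,V'_\bullet)\in\flag\times\flag;\ \dim (V_j\cap V'_i)\geq r_{i,j}(w)\text{ for all }i,j\}.
\]
Let $\Omega_w^\circ\subset\Omega_w$ be the locus where all these inequalities are equalities. Over $\FF_q$, the algebra $H_n$ specializes to the convolution algebra of invariant functions on $\flag\times\flag$. The element $T_w$ becomes the characteristic function of $\Omega_w^\circ$, and $q^{\frac{\ell(w)}{2}}C'_w$ becomes the trace of Frobenius on the intersection complex of $\Omega_w$ \cite{KL80}. Hence, if $Z\to\Omega_w$ is a small resolution, then $q^{\frac{\ell(w)}{2}}C'_w$ counts the points in its fibers.

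The variety $\Omega_w$ is smooth exactly when $w$ avoids both $3412$ and $4231$, and such $w$ are called \emph{smooth}. In this paper we keep only the first restriction.

\begin{Def}
A permutation is \emph{covexillary} if it avoids the pattern $3412$.
\end{Def}

By Fulton's description of essential sets \cite[\S 9]{Fulton}, the rank conditions needed to define $\Omega_w$ for a covexillary $w$ form a chain. That is, there are sequences $0=p_0\leq p_1\leq\dots\leq p_t=n$ and $0=p'_0\leq p'_1\leq\dots\leq p'_t=n$ such that
\begin{equation}\label{eq:chain}
\Omega_w=\{(V_\bullet,V'_\bullet);\ \dim(V_{p_k}\cap V'_{p'_k})\geq r_k\text{ for }k=0,\ldots,t\},\qquad r_k:=r_{p'_k,p_k}(w).
\end{equation}
The singularities of these varieties are those of Schubert varieties in Grassmannians (see \cite{Lascoux,AIJK}).

Now let $\chi^\lambda$ be the irreducible character of $H_n$ indexed by $\lambda\vdash n$, with $\chi^{(n)}(T_s)=q$. Write $s_\lambda,h_\lambda,e_\lambda,m_\lambda$ for the usual bases of the ring $\Lambda$ of symmetric functions. The \emph{Frobenius character} of $a\in H_n$ and the \emph{monomial characters} $\phi^\lambda$ are defined by
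\[
\ch(a)=\sum_{\lambda\vdash n}\chi^\lambda(a)s_\lambda=\sum_{\lambda\vdash n}\phi^\lambda(a)h_\lambda .
\]
Thus the linear map $s_\lambda\mapsto\chi^\lambda$ sends $m_\lambda$ to $\phi^\lambda$. We call $\ch(a)$ \emph{$h$-positive} if $\phi^\lambda(a)\in\NN[q]$ for every $\lambda$.

\begin{conjecture}[{\cite[Conjecture 2.1]{Haiman}}]\label{conj:haiman}
The character $\ch(q^{\frac{\ell(w)}{2}}C'_w)$ is $h$-positive for every $w\in S_n$.
\end{conjecture}

Haiman also predicted that the coefficients are unimodal. We do not address that part of his conjecture.

If $w$ is smooth, then $\ch(q^{\frac{\ell(w)}{2}}C'_w)$ equals the character of a codominant ($312$-avoiding) permutation, which is the omega-dual of the chromatic quasisymmetric function of an indifference graph \cite{CHSS,AN}. So the smooth case of Conjecture \ref{conj:haiman} is the $e$-positivity conjecture of Shareshian and Wachs \cite{SW}. Hikita \cite{Hikita} proved it at $q=1$, thereby settling the Stanley--Stembridge conjecture, and the graded statement is proved in the recent preprint \cite{OpenAI}.

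Haiman proposed to reach the singular permutations by writing each $\ch(C'_w)$ as a sum of codominant characters \cite[Conjecture 3.1]{Haiman}. Abreu and Nigro \cite{AN} showed that this is impossible for $w=62754381$, which is covexillary. They also found a relation that reduces certain singular permutations to smooth ones. More recently, McNulty proved Conjecture \ref{conj:haiman} for the coefficients indexed by hooks \cite{McNhook} and verified it by computer for $n\leq 10$ \cite{McNten}.

\subsection{Results}

We prove Conjecture \ref{conj:haiman} for every covexillary permutation, in the following stronger form.

\begin{theorem}\label{thm:main}
Let $w_1,\ldots,w_s\in S_n$ be covexillary permutations. Then
\[
\ch\bigl(q^{\frac{\ell(w_1)+\dots+\ell(w_s)}{2}}C'_{w_1}\cdots C'_{w_s}\bigr)
\]
is $h$-positive. In particular, Conjecture \ref{conj:haiman} holds for every permutation that avoids $3412$.
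\end{theorem}

For an invertible regular semisimple matrix $X$, consider the \emph{Lusztig variety}
\[
\Y_w(X)=\{V_\bullet;\ (V_\bullet,XV_\bullet)\in\Omega_w\}.
\]
The group $S_n$ acts on its intersection cohomology by monodromy. By a theorem of Lusztig \cite{ChaShv} (see also \cite{ANgeo}), the graded Frobenius character of this action is $\ch(q^{\frac{\ell(w)}{2}}C'_w)$. So Theorem \ref{thm:main} has the following geometric meaning.

\begin{corollary}
If $w$ avoids $3412$, then each $IH^{k}(\Y_w(X);\mathbb{C})$ has a basis that is permuted by $S_n$, with stabilizers conjugate to Young subgroups.
\end{corollary}

Products give further cases. For $321$-hexagon-avoiding $w$, the element $C'_w$ is a product of elements $C'_{s}$ with $s$ a simple transposition \cite{BW}, so Conjecture \ref{conj:haiman} holds for $w$. For longest elements of Young subgroups and $q=1$, Theorem \ref{thm:main} specializes to the inequality of \cite[Conjecture 5.2]{Stembridge}, studied recently in \cite{Pylyavskyy}. Our argument does not use \cite{Hikita} or \cite{OpenAI}.

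The proof has two steps. In Section \ref{sec:theta} we attach to a word $\ii$ in the Chevalley generators of $U_v(\mathfrak{gl}_N)$ a quantum torus, a seed, and a ring homomorphism $\Psi_\ii$ from $\Lambda$ to the torus. The coefficients of $\Psi_\ii(s_\lambda)$ are the traces, on the simple module of highest weight $\lambda$, of the products of divided powers along $\ii$. We always assume that every generator occurs in $\ii$.

\begin{theorem}\label{thm:theta}
If $\lambda$ has at most $N$ parts, then $\Psi_\ii(m_\lambda)$ is a quantum theta function.
\end{theorem}

This theorem concerns only monomials in the generators, and $C'_w$ is in general a signed sum of such monomials. The main point of the paper is that, for covexillary $w$, the signs are exactly those produced by a sequence of mutations.

\begin{theorem}\label{thm:chart}
Let $w_1,\ldots,w_s\in S_n$ be covexillary. There exist $N\geq n$, a word $\ii$, a sequence of mutations of its seed, an exponent $\xi$ and an integer $a$ with the following property. For every $\lambda\vdash n$, the coefficient of $z^\xi$ in the expansion of $\Psi_\ii(m_\lambda)$ in the mutated seed is $v^a\phi^\lambda(C'_{w_1}\cdots C'_{w_s})$.
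\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By a theorem of Davison and Mandel, recalled as (T4) below, the expansion of a quantum theta function in any seed has coefficients in $\NN[v^{\pm1}]$. Theorems \ref{thm:theta} and \ref{thm:chart} then give $\phi^\lambda(C'_{w_1}\cdots C'_{w_s})\in\NN[v^{\pm1}]$. After multiplication by $v^{\ell(w_1)+\dots+\ell(w_s)}$ this lies in $\ZZ[q]$, because $\chi^\mu(T_y)\in\ZZ[q]$ for all $\mu$ and $y$.
\end{proof}

Several ingredients are borrowed. The seeds attached to cyclic words, and their mutations, are those of Fock--Goncharov and Fock--Marshakov \cite{FG,FM}. Theorem \ref{thm:theta} is a higher rank form of the fact that Chebyshev polynomials of loops are theta functions \cite{MQ}. The passage from covexillary to Grassmannian Schubert varieties through direct sums of flags is used in \cite{AIJK}, and the small resolutions are Zelevinsky's \cite{Zel}.

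\section{Proof of Theorem \ref{thm:theta}}\label{sec:theta}

We first recall the properties of theta functions that we need. Let $L$ be a lattice with an integral skew-symmetric form $\langle\,,\rangle$, and let $L_0\subset L$ be a saturated sublattice. The \emph{quantum torus} of $L$ has $\ZZ[v^{\pm1}]$-basis $\{z^\xi\}_{\xi\in L}$, with $z^\xi z^{\xi'}=v^{\langle\xi,\xi'\rangle}z^{\xi+\xi'}$. A \emph{seed} is a basis $\seed$ of $L_0$. We write $C$ for its $\NN$-span. For $f\in\seed$ put
\[
\mu_f(\xi)=\xi+\max(0,\langle f,\xi\rangle)f,\qquad
\Phi_f(z^\xi)=\sum_{j\geq0}\qbin{\langle\xi,f\rangle}{j}z^{\xi+jf},
\]
where the bracket is the symmetric quantum binomial coefficient, defined for every integer upper argument. The map $\mu_f$ is a bijection of $L$, and the linear map $\Phi_f$ is injective. The \emph{mutation} of $\seed$ at $f$ is the seed
\[
\seed'=\{-f\}\cup\{\mu_f(g);\ g\in\seed\setminus\{f\}\}.
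\]
If a function has expansion $P$ in $\seed$, its expansion in $\seed'$ is the $P'$ with $P=\Phi_f(P')$.

For the moment set $v=1$. Gross, Hacking, Keel and Kontsevich \cite{GHKK} attach to $\seed$ a scattering diagram in $L_0^*=\operatorname{Hom}(L_0,\mathbb{R})$. Each of its walls is a cone in a hyperplane $c^\perp$, with $c\in C$ primitive, and carries a power series $G$ in $z^c$ with constant term $1$. Crossing the wall acts by $z^\xi\mapsto z^\xi G^{\pm\langle\xi,c\rangle}$. Only finitely many walls act nontrivially up to any given order. For $\xi\in L$ and generic $Q\in L_0^*$ they define a \emph{theta function}
\[
\vartheta_{\xi,Q}\in z^\xi+\sum_{c\in C\setminus\{0\}}\NN z^{\xi+c},
\]
where the sum may be infinite. (Their nondegeneracy hypotheses hold after embedding $L$ in a unimodular lattice, that is, after adding principal coefficients. This affects none of the statements below.) We write $\bar\xi=\langle\,\cdot\,,\xi\rangle\in L_0^*$.

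\begin{enumerate}
\item[(T1)] Crossing the walls along a generic path from $Q$ to $Q'$ sends $\vartheta_{\xi,Q}$ to $\vartheta_{\xi,Q'}$. No wall meets the \emph{positive chamber} $\{Q;\,Q(f)>0\text{ for all }f\in\seed\}$, and entering it through the facet in $f^\perp$ acts by $\Phi_f$ \cite[Theorems 1.12, 1.28 and 3.5]{GHKK}. We write $\vartheta_\xi$ for $\vartheta_{\xi,Q}$ with $Q$ in this chamber.

\item[(T2)] If $\xi'\neq\xi$ and $Q$ is close enough to $\bar\xi$, then $z^\xi$ does not occur in $\vartheta_{\xi',Q}$ \cite[proof of Proposition 6.4]{GHKK}.

\item[(T3)] Let $\seed'$ be the mutation of $\seed$ at $f$, with theta functions $\vartheta'$. On the half-space $Q(f)<0$, the two scattering diagrams are equivalent and $\vartheta_{\xi,Q}=\vartheta'_{\mu_f(\xi),Q}$. On the half-space $Q(f)>0$, the same holds after applying the linear map $\eta\mapsto\eta+\langle f,\eta\rangle f$ to the exponents and the induced map to $L_0^*$ \cite[Theorem 1.24 and Proposition 3.6]{GHKK}.
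\end{enumerate}

For general $v$ we use the main results of Davison and Mandel \cite{DM}.

\begin{enumerate}
\item[(T4)] There are \emph{quantum theta functions}, also written $\vartheta_\xi$, which specialize to the ones above at $v=1$. Their coefficients lie in $\NN[v^{\pm1}]$ and are invariant under $v\mapsto v^{-1}$. Their structure constants lie in $\NN[v^{\pm1}]$. If $\vartheta_\xi$ is a Laurent polynomial, then its expansion after any sequence of mutations is a Laurent polynomial with coefficients in $\NN[v^{\pm1}]$.
\end{enumerate}

We now define the seed of a word. Let $E_i,F_i$, for $1\leq i<N$, be the Chevalley generators of $U_v(\mathfrak{gl}_N)$. Let $\alpha_i\in\ZZ^N$ be the simple roots and $(\,,)$ the standard inner product. We write $\nu\leq\nu'$ if $\nu'-\nu\in\sum_i\NN\alpha_i$, and $1_\nu$ for the projector onto the weight space $\nu$. The divided powers satisfy
\begin{equation}\label{eq:EF}
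E_i^{(a)}F_i^{(b)}1_\nu=\sum_{j\geq0}\qbin{(\nu,\alpha_i)+a-b}{j}F_i^{(b-j)}E_i^{(a-j)}1_\nu
\end{equation}
for all $a,b\in\ZZ$, where negative divided powers are zero \cite[23.1.3]{Lusztig}.

Let $\ii=(X_1,\ldots,X_l)$ be a word in which every $E_i$ and every $F_i$ occurs. Let $i_k$ be the index of $X_k$. Set $\epsilon_k=1$ if $X_k=E_{i_k}$ and $\epsilon_k=-1$ if $X_k=F_{i_k}$. Let $L$ be the lattice of sequences of weights $\xi=(\xi_0,\ldots,\xi_l)$ such that
\[
\xi_l=\xi_0\qquad\text{and}\qquad \xi_k-\xi_{k-1}=\epsilon_ka_k\alpha_{i_k}\ \text{ with }a_k=a_k(\xi)\in\ZZ .
\]
Let $L_0\subset L$ consist of the sequences with entries in the root lattice. We regard a weight as a constant sequence. For $\xi,\xi'\in L$ define
\[
u(\xi)=X_l^{(a_l)}\cdots X_1^{(a_1)}1_{\xi_0},\qquad
\langle\xi,\xi'\rangle=\frac12\sum_{k=1}^l\bigl(a_k(\xi')\xi_k-a_k(\xi)\xi'_k,\ \alpha_{i_k}\bigr).
\]
The \emph{charge} of $\xi$ is $\gamma(\xi)=\sum_{\epsilon_k=1}a_k\alpha_{i_k}=\sum_{\epsilon_k=-1}a_k\alpha_{i_k}$. For a weight $\nu$ we have
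\begin{equation}\label{eq:charge}
\langle\nu,\xi\rangle=(\nu,\gamma(\xi)).
\end{equation}

Read the word cyclically, and let $k,k'$ be consecutive positions of letters of index $i$. The \emph{face} between them is the sequence $f\in L_0$ with $f_j=-\alpha_i$ for $k\leq j<k'$ and $f_j=0$ otherwise. The faces form a basis $\seed_\ii$ of $L_0$, and this is our seed. Note that $\xi\in\lambda+C$ if and only if $\xi_k\leq\lambda$ for all $k$. Since $a_k(f)=-\epsilon_k$ and $a_{k'}(f)=\epsilon_{k'}$, we find
\begin{equation}\label{eq:face}
\langle\xi,f\rangle=\frac{\epsilon_{k'}-\epsilon_k}{2}(\xi_k,\alpha_i)+a_k+a_{k'}-\sum_{\substack{k<j<k'\\ |i_j-i|=1,\ \epsilon_j=\epsilon_{k'}}}a_j .
\end{equation}
As $L$ is spanned by the faces and one weight, the form is integral.

Let $M_\lambda$ be the simple module of highest weight $\lambda$, with $M_\lambda=0$ if $\lambda$ has more than $N$ parts. Define a linear map from $\Lambda$ to the quantum torus of $L$ by
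\[
\Psi_\ii(s_\lambda)=\sum_{\xi\in L}\tr(u(\xi),M_\lambda)\,z^\xi .
\]
The lattice, the form, the seed and $\Psi_\ii$ are all compatible with cyclic rotation of $\ii$.

\begin{lemma}\label{lem:hom}
The map $\Psi_\ii$ is a ring homomorphism. If $\lambda$ has at most $N$ parts, the exponents of $\Psi_\ii(m_\lambda)$ lie in $\lambda+C$, and
\begin{equation}\label{eq:neutral}
\Psi_\ii(m_\lambda)=\sum_{\nu\in S_N\lambda}z^\nu+(\text{terms $z^\xi$ with }\gamma(\xi)>0).
\end{equation}
\end{lemma}

\begin{proof}
Adjoin $v^{\frac12}$, and use the coproduct $X\mapsto X\otimes K_i^{-1/2}+K_i^{1/2}\otimes X$ for $X\in\{E_i,F_i\}$, where $K_i1_\nu=v^{(\nu,\alpha_i)}1_\nu$. It sends $X^{(a)}$ to
\[
\sum_{a'+a''=a}X^{(a')}K_i^{a''/2}\otimes X^{(a'')}K_i^{-a'/2}.
\]
Only the terms that preserve the weight of each tensor factor contribute to a trace. Hence
\[
\tr(u(\xi),M'\otimes M'')=\sum_{\xi'+\xi''=\xi}v^{\langle\xi',\xi''\rangle}\tr(u(\xi'),M')\tr(u(\xi''),M''),
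\]
which is the first claim.

The function $m_\lambda$ is a combination of the $s_\nu$ with $\nu\leq\lambda$, and all weights of these $M_\nu$ are at most $\lambda$. This gives the second claim. Finally, if $u(\xi)\neq0$, then every $a_k$ is nonnegative. So either $\gamma(\xi)>0$, or $\xi$ is a weight and $u(\xi)=1_\xi$.
\end{proof}

Suppose that $(X_k,X_{k+1})=(F_i,E_j)$, and let $\ii'$ be the word obtained by exchanging these two letters. We call this a \emph{swap}. We identify the lattices of $\ii$ and $\ii'$ by keeping the exponent of each letter and every weight other than $\xi_k$.

\begin{lemma}\label{lem:swap}
This identification preserves the form. If $i\neq j$, then $\seed_{\ii'}=\seed_\ii$ and $\Psi_{\ii'}=\Psi_\ii$. If $i=j$, then $\seed_{\ii'}$ is the mutation of $\seed_\ii$ at the face $f$ between the two letters, and $\Psi_\ii=\Phi_f\circ\Psi_{\ii'}$.
\end{lemma}

\begin{proof}
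Let $a,b$ be the exponents of $E_j,F_i$ in $\xi$, and let $a',b'$ be those in $\xi'$. The swap changes $\sum_h a_h(\xi')(\xi_h,\alpha_{i_h})$ by $(ab'+a'b)(\alpha_i,\alpha_j)$. This is symmetric in $\xi$ and $\xi'$, so the form is unchanged. If $i\neq j$, the two letters commute and the faces stay the same.

Let $i=j$. The face $f$ has $a=b=1$, and \eqref{eq:face} gives $\langle\xi,f\rangle=(\xi_{k-1},\alpha_i)+a-b$. So $\Psi_\ii=\Phi_f\circ\Psi_{\ii'}$ is a restatement of \eqref{eq:EF}. The new face between the two letters is $-f$. If $g$ is a face of index $i$ adjacent to $f$ on one side, then $\langle g,f\rangle=-1$, and $g$ is replaced by $g+f$. If $g$ is adjacent to $f$ on both sides, then $\langle g,f\rangle=-2$, and $g$ is replaced by $g+2f$. Every other face $g$ has $\langle g,f\rangle\geq0$ and is unchanged. This is the mutation rule.
\end{proof}

Fix $\lambda$ with at most $N$ parts. Until the last proof of this section we set $v=1$. By Lemma \ref{lem:hom} and unitriangularity, there is a unique expansion
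\[
\Psi_\ii(m_\lambda)=\sum_{\xi\in\lambda+C}b_\xi\vartheta_\xi,
\]
possibly infinite, and $b_\lambda=1$. Put $\Sigma_\ii=\{\xi;\,b_\xi\neq0\}$. We want to show that $\Sigma_\ii=\{\lambda\}$.

\begin{lemma}\label{lem:support}
If the swap from $\ii$ to $\ii'$ is the mutation at $f$, then $\Sigma_{\ii'}=\mu_f(\Sigma_\ii)$.
\end{lemma}

\begin{proof}
Take $Q_+$ and $Q_-$ in the positive chambers of $\seed_\ii$ and $\seed_{\ii'}$. These chambers share a facet in $f^\perp$. By (T1), (T3) and Lemma \ref{lem:swap},
\[
\Psi_{\ii'}(m_\lambda)=\sum_\xi b_\xi\vartheta_{\xi,Q_-}=\sum_\xi b_\xi\vartheta'_{\mu_f(\xi)} .
\]
This identity holds in the completion defined by $C$, whereas $\Sigma_{\ii'}$ is defined using the cone $C'$ of $\seed_{\ii'}$. The cones $C$ and $C'$ have the same image in $L/\ZZ f$. So, by unitriangularity, it suffices to show that $\Sigma_\ii$ meets each coset of $\ZZ f$ in a finite set.

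We have $f\in\seed_\ii$ and $-f\in\seed_{\ii'}$. By (T3), the exponents of $\vartheta_{\xi,Q_\pm}$ in any one coset are therefore bounded in both directions, hence finite in number. Now let $R$ be a coset. By induction on the order defined by the image of $C$, we may assume that the smaller cosets contain only finitely many elements of $\Sigma_\ii$. Subtract the corresponding theta functions from the Laurent polynomials $\Psi_\ii(m_\lambda)$ and $\Psi_{\ii'}(m_\lambda)$. We find that $\sum_{\xi\in R}b_\xi\vartheta_{\xi,Q}$ has finitely many terms in $R$, both for $Q=Q_+$ and for $Q=Q_-$.

The number $\bar\xi(f)$ is constant for $\xi\in R$. Choose $Q\in\{Q_+,Q_-\}$ on the same side of $f^\perp$ as these $\bar\xi$, taking either point if $\bar\xi(f)=0$. Only walls in $f^\perp$ can change the part of $\vartheta_{\xi,Q}$ supported on $R$. By (T2), this part is $z^\xi$. Hence $\sum_{\xi\in R}b_\xi z^\xi$ is a finite sum.
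\end{proof}

Every word can be transformed, by swaps and a rotation, into one in which all the $F$'s precede all the $E$'s. By \eqref{eq:charge}, each of the mutations involved fixes $\lambda$. So we may assume that $\ii$ has this form.

Now swap every $F$ with every $E$, and then rotate the word back to $\ii$. The swaps of letters of equal index are mutations at vectors $c_1,\ldots,c_h$. Each $c_j$ has initial weight $0$, exponent $1$ on one letter $F_i$ and on one letter $E_i$, and exponent $0$ on all other letters. Thus $\gamma(c_j)$ is a simple root, and every simple root occurs in this way. The rotation acts on $L$ by $\tau_0(\xi)=\xi+\gamma(\xi)$, which preserves the form. By Lemma \ref{lem:support}, the bijection
\[
\tau=\tau_0\circ\mu_{c_h}\circ\dots\circ\mu_{c_1}
\]
preserves $\Sigma_\ii$. It is a tropical form of the map that exchanges the two triangular factors of a matrix.

\begin{lemma}\label{lem:fixed}
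If $\xi\in\Sigma_\ii$, then $\gamma(\xi)=0$ and $\langle\xi,c_j\rangle\geq0$ for all $j$.
\end{lemma}

\begin{proof}
For every $\eta\in L$ we have $\gamma(\tau\eta)\geq\gamma(\eta)$. Equality holds if and only if $\langle\eta,c_j\rangle\geq0$ for all $j$, and in that case $\tau\eta=\tau_0\eta$. Also, $(\tau\eta)_0=\eta_0+\gamma(\tau\eta)$.

The charges $\gamma(\tau^k\xi)$ weakly increase with $k$, while the weights $(\tau^k\xi)_0$ stay below $\lambda$. If some simple root had a positive coefficient in one of these charges, its coefficient in $(\tau^k\xi)_0-\lambda$ would tend to infinity. So all the charges are $\leq0$, and they are eventually equal to some $\gamma\leq0$.

For large $k$ and all $e\geq0$ we then have $\tau^{k+e}\xi=\tau^k\xi+e\gamma$. By \eqref{eq:charge},
\[
0\leq\langle\tau^{k+e}\xi,c_j\rangle=\langle\tau^k\xi,c_j\rangle+e\,(\gamma,\gamma(c_j)).
\]
Hence $(\gamma,\alpha_i)\geq0$ for all $i$. Together with $\gamma\leq0$, this gives $(\gamma,\gamma)\leq0$, so $\gamma=0$. Thus $\tau^k\xi$ is fixed by $\tau$ and satisfies the conclusion. Since $\tau$ is injective, $\xi=\tau^k\xi$.
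\end{proof}

\begin{proposition}\label{prop:classical}
At $v=1$ we have $\Psi_\ii(m_\lambda)=\vartheta_\lambda$.
\end{proposition}

\begin{proof}
We start with an observation about walls. Let $\eta\in L\otimes\mathbb{R}$ satisfy $\gamma(\eta)=0$ and $\langle\eta,c_j\rangle>0$ for all $j$. The point $\bar\eta$ is fixed by $\tau_0$ and lies in each half-space $Q(c_j)<0$. By (T3), the germ of the scattering diagram at $\bar\eta$ is invariant under $\tau_0$. Suppose that $z^c$ occurs in the wall-crossing function at points arbitrarily close to $\bar\eta$. Then the same is true of $z^{c+e\gamma(c)}$ for every $e\in\ZZ$. All these exponents lie in $C$, which contains no line. Hence $\gamma(c)=0$.

Let $\xi\in\Sigma_\ii$. By (T1) and (T2), we can compute $b_\xi$ by transporting $\Psi_\ii(m_\lambda)$ to a point near $\bar\xi$ and taking the coefficient of $z^\xi$. Only finitely many walls affect this coefficient, and we ignore the others.

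Choose a strictly dominant weight $\rho$, a generic point $Q_+$ of the positive chamber, a small $\varepsilon>0$, and then a large real number $R$. Follow the two segments
\[
Q_+\ \longrightarrow\ Q_++R\bar\rho\ \longrightarrow\ Q_++R(\bar\xi+\varepsilon\bar\rho).
\]
Walls are cones, so the endpoint may be rescaled to a point near $\bar\xi$. If the first segment crosses $c^\perp$ with $c\in C$, then $\bar\rho(c)<0$, that is, $(\rho,\gamma(c))>0$. After rescaling, the second segment is close to the segment from $\bar\rho$ to $\bar\xi+\varepsilon\bar\rho$. By Lemma \ref{lem:fixed}, the observation above applies to every point of the latter. So the second segment only crosses walls with $\gamma(c)=0$.

Grade the monomials $z^\eta$ by $(\rho,\gamma(\eta))$. By \eqref{eq:neutral}, the function $\Psi_\ii(m_\lambda)$ has no terms of negative degree, and its part of degree zero is $\sum_{\nu\in S_N\lambda}z^\nu$. The walls on the first segment only change terms of positive degree. The walls on the second segment preserve degrees, and they fix each $z^\nu$ by \eqref{eq:charge}. So the part of degree zero is the same at the end of the path as at the start.

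Since $z^\xi$ has degree zero and $b_\xi\neq0$, it follows that $\xi\in S_N\lambda$. The inequalities $\langle\xi,c_j\rangle\geq0$ say that $\xi$ is dominant. Hence $\xi=\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
We return to general $v$. The module $M_{(1^k)}$ has one-dimensional weight spaces, and in its standard basis the generators act by matrices of zeros and ones. So every coefficient of $\Psi_\ii(e_k)$ is $0$ or $1$. An element of $\NN[v^{\pm1}]$ that is invariant under $v\mapsto v^{-1}$ and takes the value $0$ or $1$ at $v=1$ is constant. Therefore Proposition \ref{prop:classical} and (T4) give $\Psi_\ii(e_k)=\vartheta_{(1^k)}$ for $k\leq N$.

By Lemma \ref{lem:hom} and (T4), each $\Psi_\ii(e_\kappa)$ is then a combination of quantum theta functions with coefficients in $\NN[v^{\pm1}]$. Setting $v=1$ and using Proposition \ref{prop:classical}, we see that only the $\vartheta_\nu$ with $\nu$ a partition of $|\kappa|$ can occur. Consequently
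\[
\Psi_\ii(m_\lambda)=\sum_\nu b_\nu(v)\vartheta_\nu,
\]
a finite sum over partitions. For partitions $\nu\neq\nu'$, the monomial $z^\nu$ does not occur in $\vartheta_{\nu'}$ at $v=1$, by \eqref{eq:neutral}. By positivity it does not occur for general $v$ either. So $b_\nu(v)$ is the coefficient of $z^\nu$ in $\Psi_\ii(m_\lambda)$, which is $\delta_{\lambda,\nu}$. Thus $\Psi_\ii(m_\lambda)=\vartheta_\lambda$.
\end{proof}

\section{Proof of Theorem \ref{thm:chart}}\label{sec:chart}

We index Zelevinsky's resolutions by triangulations of a polygon. One triangulation gives monomials in the Chevalley generators, and flips turn out to be mutations.

Fix sequences $(p_k)$ and $(p'_k)$ as in \eqref{eq:chain}, and consider a convex polygon with vertices $0,1,\ldots,t+1$. Let $(V_\bullet,V'_\bullet)$ be a pair of complete flags in an $n$-dimensional space $V$. We attach to the sides of the polygon the following subspaces of $V\oplus V$:
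\[
U_{k,k+1}=V_{p_k}\oplus V'_{p'_k}\quad(0\leq k\leq t),\qquad U_{0,t+1}=\Delta:=\{(x,x);\,x\in V\}.
\]
Their dimensions are denoted by $d_{k,k+1}=p_k+p'_k$ and $d_{0,t+1}=n$.

\begin{Def}
Let $\T$ be a triangulation of the polygon, and let $\dd=(d_e)$ assign an integer to each diagonal $e$ of $\T$. The variety $Z_\T(\dd)\to\flag\times\flag$ parametrizes pairs of flags together with subspaces $U_e\subset V\oplus V$ of dimension $d_e$, one for each diagonal, such that
\begin{equation}\label{eq:triangle}
U_{jk}\subset U_{jl}\subset U_{kl}\qquad\text{for every triangle $j<k<l$ of $\T$.}
\end{equation}
Over $\FF_q$, let $\zeta_\T(\dd)$ be the function on $\flag\times\flag$ given by $v^{-\delta}$ times the number of points in the fiber, where
\[
\delta=\sum_{j<k<l\text{ triangle of }\T}(d_{jl}-d_{jk})(d_{kl}-d_{jl}).
\]
\end{Def}

\begin{proposition}\label{prop:small}
Let $w$ be covexillary, with $\Omega_w$ given by \eqref{eq:chain}. Set $d_{jl}=p_j+p'_j+r_{l-1}-r_j$. Then there is a triangulation $\T$ for which $Z_\T(\dd)\to\Omega_w$ is a small resolution. In particular, $\zeta_\T(\dd)$ is a power of $v$ times $C'_w$.
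\end{proposition}

\begin{proof}
Fix a flag $V^0_\bullet$ and put $A_k=V^0_{p_k}\oplus V^0_{p'_k}$. Consider the Schubert variety
\[
S=\{U\in\operatorname{Gr}(n,V\oplus V);\ \dim(U\cap A_k)\geq r_k\text{ for all }k\}.
\]
Zelevinsky resolves $S$ by repeating the following step. Choose $k$, and choose a subspace $A$ with $A_{k-1}\subset A\subset A_k$ and $\dim A/A_{k-1}=r_k-r_{k-1}$. Then replace the two conditions on $A_{k-1}$ and $A_k$ by the single condition $\dim(U\cap A)\geq r_k$. After $t$ steps one subspace remains, and it is $U$ itself. The resulting tower of Grassmann bundles maps birationally onto $S$, and for a suitable order of the steps this map is small \cite{Zel}. (Redundant conditions on $U$ can be removed first, by steps that involve no choice.)

Each step cuts one triangle off the polygon, so an order of the steps determines a triangulation $\T$. The tower is the variety of subspaces satisfying \eqref{eq:triangle}, with $U_{k,k+1}=A_k$, with $U_{0,t+1}=U$ variable, and with the dimensions $d_{jl}$ in the statement.

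Now consider the two smooth maps
\[
\flag\times\flag\longleftarrow GL(V)\times GL(V)\longrightarrow\operatorname{Gr}(n,V\oplus V),
\]
which send $(g,g')$ to $(gV^0_\bullet,g'V^0_\bullet)$ and to $(g\oplus g')^{-1}\Delta$. The first is surjective. Since $(V_p\oplus V'_{p'})\cap\Delta\cong V_p\cap V'_{p'}$, the preimage of $\Omega_w$ equals the preimage of $S$. The pullback of $Z_\T(\dd)$ is isomorphic to the pullback of Zelevinsky's tower. Being a small resolution is local in the smooth topology, so the result follows.
\end{proof}

Next we recall the geometric form of the monomials $u(\xi)$, due to Beilinson, Lusztig and MacPherson \cite{BLM}. Consider partial flags $0=W_0\subset W_1\subset\dots\subset W_N=\FF_q^n$, of weight $\nu=(\dim W_i/W_{i-1})_i$. The algebra $U_v(\mathfrak{gl}_N)$ acts on the modules $M_\lambda$ with $\lambda\vdash n$ through the convolution algebra of invariant functions on pairs of such flags. Its generators act as follows.
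\begin{itemize}
\item The element $E_i^{(a)}1_\nu$ is $v^{-a(\nu_{i+1}-a)}$ times the correspondence that enlarges $W_i$ by $a$ dimensions.
\item The element $F_i^{(a)}1_\nu$ is $v^{-a(\nu_i-a)}$ times the correspondence that shrinks $W_i$ by $a$ dimensions.
\end{itemize}
For $N\geq n$ and $\omega=(0^{N-n},1^n)$, the functions on pairs of flags of weight $\omega$ form $H_n$, and the $H_n$-module $1_\omega M_\lambda$ has character $\chi^\lambda$. The order in which convolution is written is immaterial, because $\chi^\lambda(T_y)=\chi^\lambda(T_{y^{-1}})$. Hence
\begin{equation}\label{eq:coefficient}
\text{if $\xi_0=\omega$, then the coefficient of $z^\xi$ in $\Psi_\ii(m_\lambda)$ is $\phi^\lambda(u(\xi))$.}
\end{equation}

Each diagonal $e$ of a triangulation lies in a quadrilateral $i<j<k<l$ formed by two of its triangles. We define $\sigma_e=\sigma_e(\T,\dd)$ by
\[
\sigma_e=\begin{cases}
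\phantom{-(}d_{jk}+d_{il}-d_{ij}-d_{kl}&\text{if }e=ik,\\
-(d_{jk}+d_{il}-d_{ij}-d_{kl})&\text{if }e=jl.
\end{cases}
\]
Let $\T_0$ be the \emph{fan}, that is, the triangulation all of whose diagonals contain the vertex $0$.

\begin{lemma}\label{lem:fan}
Let $N\geq n+t$. There are a word $\ii$, faces $f_e$ of $\ii$ indexed by the diagonals of $\T_0$, an affine map $\dd\mapsto\xi(\dd)\in L$ with $\xi(\dd)_0=\omega$, and an integer $a$, such that for all $\dd$:
\begin{enumerate}
\item adding $f_e$ to $\xi(\dd)$ lowers $d_e$ by one and leaves the other coordinates unchanged;
\item $\langle\xi(\dd),f_e\rangle=\sigma_e(\T_0,\dd)$;
\item $u(\xi(\dd))=v^a\zeta_{\T_0}(\dd)$ in $H_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $d_k=d_{0,k+1}$, so that $d_0=0$ and $d_t=n$. For the fan, \eqref{eq:triangle} forces every $U_{0,k+1}$ to lie in $\Delta$. So the fiber of $Z_{\T_0}(\dd)$ consists of the chains $W_1\subset\dots\subset W_{t-1}$ in $V$ with $\dim W_k=d_k$ and $W_k\subset V_{p_k}\cap V'_{p'_k}$.

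We build the word from three parts. The first part passes from $(0,\ldots,0,V_1,\ldots,V_n)$ to $(V_{p_1},\ldots,V_{p_{t-1}},V,\ldots,V)$. To do this, for $k=1,\ldots,t$ in turn, we copy $V_{p_k}$ to the left, one position at a time, until it reaches position $k$. Each move is a divided power of some $E_i$ and involves no choice. The second part is
\[
F_1,\ldots,F_{t-1},E_{t-1},\ldots,E_1,
\]
with exponent $p_k-d_k$ on $F_k$ and exponent $p'_k-d_k$ on $E_k$. The third part is the first part for the sequence $(p'_k)$, run backwards, with $F$'s in place of $E$'s. Finally, we append letters with exponent zero so that every generator occurs.

Let $\xi(\dd)$ be the resulting sequence of weights, and let $f_{0,k+1}$ be the face between the letters $F_k$ and $E_k$ of the second part. Item (1) is clear. For item (2), Equation \eqref{eq:face} gives
\begin{align*}
\langle\xi(\dd),f_{0,k+1}\rangle&=(2d_k-d_{k-1}-p_{k+1})+(p_k-d_k)+(p'_k-d_k)-(p'_{k+1}-d_{k+1})\\
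&=d_{k,k+1}+d_{0,k+2}-d_{0,k}-d_{k+1,k+2}=\sigma_{0,k+1}.
\end{align*}

For item (3), the product of the correspondences counts exactly the chains $W_\bullet$ above. The second part contributes the normalizing factor $v^{-\delta'}$, where
\[
\delta'=\sum_{k=1}^{t-1}\bigl((p_k-d_k)(d_k-d_{k-1})+(p'_k-d_k)(p'_{k+1}-p'_k)\bigr).
\]
On the other hand, $\delta=\sum_{k=1}^t(d_k-d_{k-1})(p_k+p'_k-d_k)$. Summation by parts gives
\[
\delta-\delta'=n^2-\sum_{k=1}^{t-1}p'_k(p'_{k+1}-p'_k).
\]
This does not depend on $\dd$, and neither do the normalizing factors of the other two parts.
\end{proof}

\begin{lemma}\label{lem:flip}
Let $\T'$ be obtained from $\T$ by replacing the diagonal $ik$ of a quadrilateral $i<j<k<l$ by $jl$. Given $\dd$ for $\T$ and $h\geq0$, let $\dd'_h$ agree with $\dd$ on the common diagonals and have $d_{jl}=d_{jk}+d_{il}-d_{ik}-h$. Then
\begin{equation}\label{eq:flip}
\zeta_\T(\dd)=\sum_{h\geq0}\qbin{\sigma_{ik}(\T,\dd)}{h}\zeta_{\T'}(\dd'_h).
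\end{equation}
Moreover, for every common diagonal $e$,
\begin{equation}\label{eq:sigma}
\sigma_e(\T',\dd'_0)=\begin{cases}\sigma_e(\T,\dd)+\sigma_{ik}(\T,\dd)&\text{if }e\in\{jk,il\},\\ \sigma_e(\T,\dd)&\text{otherwise.}\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Fix the two flags and the subspaces on the common diagonals, subject to \eqref{eq:triangle} for the common triangles. Induction on the triangulated polygon cut off by $jk$ gives $U_{j,j+1}\subset U_{jk}\subset U_{k-1,k}$, and similarly for $ij$ and $kl$. Hence $U_{ij}\subset U_{jk}\subset U_{kl}$. Unless $U_{ij}\subset U_{il}\subset U_{kl}$, the fixed data contribute nothing to either side of \eqref{eq:flip}. So we may regard
\[
A=U_{jk}/U_{ij}\qquad\text{and}\qquad B=U_{il}/U_{ij}
\]
as subspaces of $W=U_{kl}/U_{ij}$.

Choosing $U_{ik}$ amounts to choosing a subspace of $A\cap B$. Choosing $U_{jl}$ amounts to choosing a subspace of $W$ that contains $A+B$. Put $a=d_{il}-d_{ik}$, $b=d_{jk}-d_{ik}$ and $\nu=(\dim A,\dim W/A)$. In the convolution algebra of two-step flags in $W$, these two counts are the values at $(A,B)$ of
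\[
E_1^{(a)}F_1^{(b)}1_\nu\qquad\text{and}\qquad F_1^{(b-h)}E_1^{(a-h)}1_\nu,
\]
up to the normalizing powers of $v$. In each case those powers are exactly the contributions to $v^{-\delta}$ of the two triangles of the quadrilateral. Since $(\nu,\alpha_1)+a-b=\sigma_{ik}$, Equation \eqref{eq:flip} follows from \eqref{eq:EF}.

For \eqref{eq:sigma}, observe that $\sigma_e$ is a sum of contributions from the two triangles containing $e$. A triangle $x<y<z$ contributes $d_{xz}-d_{yz}$ to $xy$, contributes $d_{xy}-d_{xz}$ to $yz$, and contributes $d_{yz}-d_{xy}$ to $xz$. So the flip changes the contributions to the sides of the quadrilateral as follows:
\begin{align*}
jk&:\ d_{ij}-d_{ik}\ \mapsto\ d_{jl}-d_{kl},& ij&:\ d_{ik}-d_{jk}\ \mapsto\ d_{il}-d_{jl},\\
il&:\ d_{kl}-d_{ik}\ \mapsto\ d_{jl}-d_{ij},& kl&:\ d_{ik}-d_{il}\ \mapsto\ d_{jk}-d_{jl}.
\end{align*}
Substitute $d_{jl}=d_{jk}+d_{il}-d_{ik}$. The two contributions on the left increase by $\sigma_{ik}$, and the two on the right are unchanged.
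\end{proof}

Every triangulation can be reached from $\T_0$ by flips in the direction of Lemma \ref{lem:flip}. Indeed, a triangulation other than $\T_0$ has a triangle $0<j<l$ in which $jl$ is a diagonal, and flipping $jl$ back increases the number of diagonals at $0$. Since \eqref{eq:flip} is unitriangular, it follows from Lemma \ref{lem:fan} that each $\zeta_\T(\dd)$ is the specialization of an element of $H_n$. We denote that element by the same symbol.

\begin{proof}[Proof of Theorem \ref{thm:chart}]
Take one polygon for each of $w_1,\ldots,w_s$. A triangulation $\T$ now means a triangulation of each polygon, and $\zeta_\T(\dd)$ means the product, in order, of the $s$ corresponding elements of $H_n$. Choose $N$ large, and let $\ii$ be the concatenation of the $s$ words of Lemma \ref{lem:fan}.

We claim that for each $\T$ there are a seed $\seed_\T$ obtained from $\seed_\ii$ by mutations, vectors $f_e\in\seed_\T$ indexed by the diagonals of $\T$, and an affine map $\dd\mapsto\xi_\T(\dd)\in L$, such that:
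\begin{enumerate}
\item adding $f_e$ to $\xi_\T(\dd)$ lowers $d_e$ by one and leaves the other coordinates unchanged;
\item $\langle\xi_\T(\dd),f_e\rangle=\sigma_e(\T,\dd)$;
\item for every $\lambda\vdash n$, the coefficient of $z^{\xi_\T(\dd)}$ in the expansion of $\Psi_\ii(m_\lambda)$ in $\seed_\T$ is $v^a\phi^\lambda(\zeta_\T(\dd))$.
\end{enumerate}
Here $a$ is an integer independent of $\T$, $\dd$ and $\lambda$. When every polygon carries the fan, the claim follows from Lemma \ref{lem:fan} and \eqref{eq:coefficient}. Concatenation does not affect item (2), because \eqref{eq:face} only involves the letters along the face.

Assume the claim for $\T$, and let $\T'$ be as in Lemma \ref{lem:flip}. Let $\seed_{\T'}$ be the mutation of $\seed_\T$ at $f=f_{ik}$. Put $f'_{jl}=-f$, and put $f'_e=\mu_f(f_e)$ for the common diagonals. By (1) and (2), $\langle f,f_e\rangle$ is the coefficient of $d_e$ in $\sigma_{ik}$. Hence
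\[
f'_e=\begin{cases}f_e+f&\text{if }e\in\{jk,il\},\\ f_e&\text{otherwise.}\end{cases}
\]
Define $\xi_{\T'}$ by $\xi_{\T'}(\dd'_0)=\xi_\T(\dd)$. Then (1) holds for $\T'$ because $d_{jl}=d_{jk}+d_{il}-d_{ik}$ in $\dd'_0$. Item (2) follows from \eqref{eq:sigma} and from $\sigma_{jl}=-\sigma_{ik}$.

For (3), note that $\xi_{\T'}(\dd'_h)=\xi_\T(\dd)-hf$ and $\langle\xi_{\T'}(\dd'_h),f\rangle=\sigma_{ik}(\T,\dd)$. So \eqref{eq:flip} says that
\[
\sum_{\dd}\phi^\lambda(\zeta_\T(\dd))\,z^{\xi_\T(\dd)}=\Phi_f\Bigl(\sum_{\dd'}\phi^\lambda(\zeta_{\T'}(\dd'))\,z^{\xi_{\T'}(\dd')}\Bigr).
\]
The common image of $\xi_\T$ and $\xi_{\T'}$ is a union of cosets of $\ZZ f$. The map $\Phi_f$ is injective and acts on each coset separately. Hence (3) for $\T$ implies (3) for $\T'$, and the claim is proved.

Finally, apply the claim to the triangulations and dimensions given by Proposition \ref{prop:small}. For these, $\zeta_\T(\dd)$ is a power of $v$ times $C'_{w_1}\cdots C'_{w_s}$.
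\end{proof}

\begin{Exa}
Let $w=7324651$. Then
\[
\Omega_w=\{(V_\bullet,V'_\bullet);\ \dim(V_3\cap V'_3)\geq2,\ \dim(V_4\cap V'_4)\geq3\},
\]
and the polygon is a pentagon. The fan has diagonals $02$ and $03$, and $Z_{\T_0}(2,3)\to\Omega_w$ is a resolution. It is not small, since its general fiber over the codimension $4$ locus $V_3=V'_3$ is $\mathbb{P}^2$. This locus is $\Omega_y$ for $y=3217654$.

Flipping $02$ to $13$ gives a small resolution. The new subspace $U_{13}$ corresponds to a line in $V_4/V_3\oplus V'_4/V'_3$. We have $\sigma_{02}=6+3-0-8=1$, so \eqref{eq:flip} gives, up to a common power of $v$,
\[
\zeta_{\T_0}(2,3)=C'_w+C'_y,\qquad \zeta_{\T_0}(3,3)=C'_y .
\]
Positivity in the initial seed only shows that $\phi^\lambda(C'_w+C'_y)$ and $\phi^\lambda(C'_y)$ lie in $\NN[v^{\pm1}]$. Their difference $\phi^\lambda(C'_w)$ becomes a single coefficient after one mutation.
\end{Exa}

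\subsection{Permutations containing $3412$}

Theorem \ref{thm:theta} holds for every word, so the restriction on $w$ enters only through Theorem \ref{thm:chart}. Its proof depends on a small resolution, and a general Schubert variety has none. For such $w$ one can still obtain $C'_w$ from monomials by subtracting the extra summands in the decomposition theorem. However, we do not know that these subtractions preserve $h$-positivity, and we have no reason to expect that mutations always account for them. Conjecture \ref{conj:haiman} therefore remains open in general. An answer to the following question would show how far the present method reaches.

\begin{Question}
For which $w\in S_n$ is there a word $\ii$ such that $C'_w$, up to a power of $v$, is a single coefficient of the series $\sum_\xi u(\xi)z^\xi$ after a sequence of mutations at faces $f$ with $f_0=0$?
\end{Question}

\end{document}
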